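# Weakly Interacting Fermions as a Positive Pfaffian Gas: Rapid Mixing and the Threshold for Classical Simulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Free fermions are exactly solvable, and it is an open problem how strong an interaction can be added before classical simulation becomes hard. Known polynomial-time algorithms require locality or decay of the free system. We determine the threshold for the partition function up to logarithmic factors, with no such requirement. Let $H_0$ be any quadratic Hamiltonian with single-particle energies in $[\Delta,W]$, where $\Delta=0$ is allowed. Let $V$ be an even interaction of degree at most $2k$ and strength $U$ per mode, and put $\Lambda=\max(1/\beta,\Delta)$. We give a fully polynomial randomized approximation scheme for $\operatorname{tr}e^{-\beta(H_0+V)}$ when $U\le\Lambda/\{C\log(2+W/\Lambda)\}^k$. None exists for $U\le4\Lambda$ unless $\mathrm{NP}=\mathrm{RP}$. The algorithm also yields thermal correlations and, when $\Delta>0$, the ground-state energy. The main step is a whitening of the propagator in imaginary time, under which the Dyson series becomes a polymer gas with nonnegative weights. A birth-and-death chain for this gas mixes rapidly.

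## 1. Introduction

Computing equilibrium properties of interacting fermions is a basic task in condensed matter physics and chemistry. Monte Carlo methods for it generally suffer from the sign problem, and the worst case is intractable (Troyer and Wiese, 2005). A natural place to look for efficient algorithms is near free fermions:
$$H=H_0+V,\qquad Z=\operatorname{tr}e^{-\beta H},$$
where $H_0$ is quadratic and $V$ has small strength $U$ at each mode. The norm of $V$ still grows with the system size.

Chen et al. (2025) gave the first polynomial-time classical algorithm for $Z$ in this regime. Han, Zhao and Liu (2026) gave a classical Gibbs sampler for geometrically local systems with $U\le e^{-\Theta(\beta)}$. They asked for the optimal interaction threshold for classical simulability, and whether geometric locality can be removed. We study both questions for partition functions and expectation values:

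*For an arbitrary quadratic Hamiltonian, how large can the interaction be, relative to the temperature or the single-particle gap, if equilibrium quantities are to remain computable in classical polynomial time?*

Perturbation theory does not answer this question. Its tree expansion pays, at every vertex, for an absolute row sum of the free propagator. This row sum grows with the correlation length on a lattice. For nonlocal hopping on $n$ modes it can be of order $\sqrt n$, even when the hopping matrix has norm one. The operator norm of the propagator is always bounded, and we develop an algorithm that uses only spectral information of this kind.

### 1.1. Our contributions

Write $\Lambda=\max(1/\beta,\Delta)$ and $L=\log_2(2+W/\Lambda)$.

**A nearly optimal threshold.** We give a fully polynomial randomized approximation scheme (FPRAS) for $Z$ when $U\le\Lambda/(C_0L)^k$, for every quadratic $H_0$ (Theorem 5.2). The problem is hard for $U\le4\Lambda$ (Theorem 3.2). For quartic interactions the two bounds differ by $O(L^2)$, independently of the system size. They match up to constants when $W=O(\Lambda)$.

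**An expansion with no sign problem.** We rewrite $Z$ exactly as an integral of nonnegative Pfaffian weights (Theorem 4.3). Arbitrary doping, flux, frustration and pairing are allowed.

**Rapid mixing without spatial decay.** A birth-and-death chain for these weights mixes in $O(N\log N)$ steps, where $N\le n(1+\beta\Delta)$ (Theorem 5.1).

**Correlations and ground states.** We estimate thermal expectations in polynomial time. When $\Delta>0$, the threshold stays positive as $\beta\to\infty$, and we obtain the ground-state energy to inverse-polynomial error (Corollaries 5.4 and 5.5).

We do not know whether the factor $L^k$ is necessary, and our constants are far from practical. The algorithm does not sample measurement outcomes of the Gibbs state. The interaction may have any range but must be summable at each mode.

### 1.2. Closely related literature

**Weakly interacting fermions.** Tong and Zhan (2025) and Šmíd et al. (2025) gave quantum Gibbs samplers for lattice systems at fixed temperature and sufficiently weak coupling. The closest classical result is that of Chen et al. (2025). It requires $UL_g\le C(\beta)$, where $L_g$ is the largest absolute row sum of the propagator and $C(\beta)$ in general vanishes as $\beta\to\infty$. Their algorithm is faster than ours on lattices, but it does not cover a fixed $U$ once $L_g$ grows with $n$.

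Facelli et al. (2026) give a deterministic propagation algorithm at weak coupling, and Bakshi, Moitra and Tan (2026) treat the complementary regime of strong on-site interactions. Bu and Ren (2026) show that, for the Gibbs state to be a mixture of Gaussian states, a threshold exponentially small in $\beta$ is in general necessary. Our algorithm therefore works well outside that regime.

At zero temperature, Hastings (2019) and De Roeck and Salmhofer (2019) prove stability of the gap for local systems. Quasi-adiabatic continuation then gives a quasi-polynomial algorithm, as discussed by Chen et al. (2025). The polynomial algorithm of Bravyi, DiVincenzo and Loss (2008) concerns spins with a product unperturbed ground state.

**Positive representations and polymer dynamics.** Determinantal sampling of the Dyson series (Rubtsov, Savkin and Lichtenstein, 2005) and Gaussian Monte Carlo (Corney and Drummond, 2004) are established numerical methods without general running-time guarantees. Our proof uses the following known ideas.

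- Random signs split a monomial into products of quadratic factors, as in Ramkumar et al. (2026) and Han, Zhao and Liu (2026), following Bakshi et al. (2024).
- The jump caused by time ordering needs separate treatment in determinant bounds (Pedra and Salmhofer, 2008).
- Hard-core partition functions at small negative activities are positive (Shearer, 1985; Scott and Sokal, 2005).
- Polymer birth-and-death chains were studied by Fernández, Ferrari and Garcia (2001) and Chen et al. (2021). We analyze ours by path coupling (Bubley and Dyer, 1997) and implement it with a recursive coin in the spirit of Anand and Jerrum (2022).

### 1.3. Organization

Section 2 defines the model. Section 3 gives the Dyson series and the hardness bound. Section 4 constructs the positive expansion, and Section 5 gives the algorithm and its extensions. The appendices contain the proofs.

## 2. Model setting

Let $n$ be even, and let $\gamma_1,\dots,\gamma_n$ be Hermitian operators on $\mathbb C^{2^{n/2}}$ with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\cdot\mathbf 1\{a=b\}$. For $X=\{a_1<\dots<a_{2j}\}$, the monomial $\Gamma_X=i^j\gamma_{a_1}\cdots\gamma_{a_{2j}}$ is Hermitian and has norm one. We consider
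$$H_0=\frac14\sum_{a,b}h_{ab}\gamma_a\gamma_b,\qquad V=\sum_Xv_X\Gamma_X,\qquad U=\max_a\sum_{X\ni a}|v_X|.$$
Here $h=h^*=-h^\top$, the coefficients $v_X$ are real, and $X$ ranges over nonempty even sets of size at most $2k$. The eigenvalues of $h$ are $\pm E_1,\dots,\pm E_{n/2}$ with $E_j\ge0$, and
$$Z_0=\operatorname{tr}e^{-\beta H_0}=\prod_j2\cosh(\beta E_j/2).$$

**Example 2.1 (Hubbard model).** Let $H_0$ describe any hopping between spinful sites, including chemical potentials, and let $V=g\sum_x(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$. Then $k=2$ and $U=|g|/4$. The $E_j$ are the absolute eigenvalues of the hopping matrix.

**Assumption 2.2 (Spectral window).** Numbers $0\le\Delta\le W$ are given with $\Delta\le E_j\le W$ for all $j$.

This is no restriction, since one may take $\Delta=0$ and $W=\|h\|$. Recall that
$$\Lambda=\max(1/\beta,\Delta),\qquad L=\log_2(2+W/\Lambda).$$

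**Assumption 2.3 (Weak interaction).** With $C_0=10^7$,
$$U\le U_*:=\Lambda/(C_0L)^k.$$

In Example 2.1 with $\Delta=0$, this reads $\beta|g|\le c/\log^2(2+\beta W)$ for an absolute constant $c$. We assume $U>0$, since otherwise $Z=Z_0$.

## 3. The propagator, the Dyson series and the hardness bound

### 3.1. Cells and the Dyson series

Put $m=\max(1,\lceil\beta\Delta\rceil)$ and $\ell=\beta/m$. Then
$$\ell\le1/\Lambda,\qquad\text{and}\qquad\ell\Delta\ge1/2\ \text{ if }m\ge2.\tag{3.1}$$
Imaginary times range over the union of the open intervals $I_j=((j-1)\ell,j\ell)$, $1\le j\le m$. Write $\tau\sim\tau'$ if the two times lie in the same interval.

A *layer* is a set $I_j\cup I_{m+1-j}$, so each layer is invariant under $\tau\mapsto\beta-\tau$. A *cell* is a pair consisting of an index $a\in[n]$ and a layer. We fix an order on the set $\mathcal C$ of cells, which has size
$$N=n\lceil m/2\rceil\le n(1+\beta\Delta).$$

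Let $\mathcal E$ be the complex vector space with basis $\{e_{a,\tau}\}$. Products of vectors are taken in its exterior algebra, where even elements commute. An antisymmetric bilinear form $K$ defines a linear functional on even elements by
$$\langle u_1\cdots u_{2q}\rangle_K=\operatorname{Pf}[K(u_i,u_j)],\qquad\langle1\rangle_K=1.$$
The free propagator is the form
$$K(e_{a,\tau},e_{b,\tau'})=i\,g(\tau-\tau')_{ab},\qquad g(s)=\{\operatorname{sgn}s+\tanh(\beta h/2)\}e^{-sh},\tag{3.2}$$
where $\operatorname{sgn}0=0$.

A *vertex* is a pair $\alpha=(X,\tau)$. It *touches* the cells containing $(a,\tau)$ for $a\in X$. Give vertices the measure $\nu=|v_X|\,d\tau$, and put $\psi_\alpha=-\operatorname{sgn}(v_X)\prod_{a\in X}e_{a,\tau}$, with $a$ increasing. For any measure $\mu$, let $\mu^\otimes$ be the measure on finite sets defined by
$$\int F\,d\mu^\otimes=\sum_{p\ge0}\frac1{p!}\int F(\{x_1,\dots,x_p\})\,\mu(dx_1)\cdots\mu(dx_p).$$

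**Lemma 3.1 (Dyson series).** With absolute convergence,
$$\frac Z{Z_0}=\int\Big\langle\prod_{\alpha\in\xi}\psi_\alpha\Big\rangle_K\,\nu^\otimes(d\xi).\tag{3.3}$$

The integrand is complex in general, which is the sign problem in this representation.

### 3.2. The hardness bound

**Theorem 3.2 (Hardness).** Fix $k\ge2$ and rational numbers $\beta>0$ and $0\le\Delta\le W$. Unless $\mathrm{NP}=\mathrm{RP}$, there is no FPRAS for $Z$ over the Hamiltonians that satisfy Assumption 2.2 and $U\le4\Lambda$.

This follows directly from the hardness of the antiferromagnetic Ising model. It identifies $\Lambda$ as the largest scale that a general algorithm can reach.

## 4. Whitening and the positive expansion

### 4.1. The whitened propagator

We first separate the jump of $K$ at equal times. Write $K=K_0+K_1$, where
$$K_0(e_{a,\tau},e_{b,\tau'})=i\,\mathbf 1\{a=b,\ \tau\sim\tau'\}\operatorname{sgn}(\tau-\tau').$$
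The form $K_0$ never joins different cells. The remainder $K_1$ may join all of them.

Put $J=\lceil\log_2(1+\ell W)\rceil$, and define a Hermitian inner product on $\mathcal E$ by
$$(e_{a,\tau},e_{b,\tau'})=40\cdot\mathbf 1\{a=b,\ \tau\sim\tau'\}\sum_{j=0}^Je^{-2^j|\tau-\tau'|/\ell}.\tag{4.1}$$
Different cells are orthogonal, and every basis vector satisfies
$$1+\|e_{a,\tau}\|^2=B:=1+40(J+1)\le121L.$$
Let $\Theta$ be the antilinear isometry with $\Theta e_{a,\tau}=e_{a,\beta-\tau}$, extended multiplicatively to the exterior algebra. Call $u$ *real* if $\Theta u=u$.

**Lemma 4.1 (Whitening).** Under Assumption 2.2, for all $u,w\in\mathcal E$,
$$|K_1(u,w)|\le\|u\|\,\|w\|,\qquad K_j(\Theta u,\Theta w)=\overline{K_j(u,w)}\quad(j=0,1).$$
In particular, $K_1$ and the inner product take real values on real vectors.

The metric (4.1) rescales each time frequency by a bound on the size of $K_1$ at that frequency. It does not depend on the eigenvectors of $h$. Its only cost is the squared length $O(L)$ of a basis vector.

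### 4.2. Polymers and decorations

Two vertices *overlap* if they touch a common cell. A *polymer* $\xi$ is a nonempty finite set of vertices whose overlap graph is connected. Write $p=p(\xi)$ for its number of vertices and $S=S(\xi)$ for its *support*, the set of cells it touches. Then $|S|\le2kp$. On polymers define
$$\lambda_0(d\xi)=(36B)^{kp}\,\nu^\otimes(d\xi).$$
To *draw* from a measure of mass at most one means to sample from it and report failure with the remaining probability.

**Lemma 4.2 (Diluteness).** Under Assumption 2.3, for every cell $y$,
$$\int_{y\in S(\xi)}11^{kp}\,\lambda_0(d\xi)\le\theta:=\frac1{14k}.\tag{4.2}$$
Moreover, let $0\le F(\xi)\le11^{kp}$ be efficiently computable. One can draw from $\mathbf 1\{y\in S\}F\lambda_0$ by choosing $p\ge1$ with probability $2^{-p}$ and then spending time polynomial in $p$ and the input size.

We now express the contribution of a polymer through short real vectors. Write $\prod_{\alpha\in\xi}\psi_\alpha=\pm e_1\cdots e_d$, where the $e_i$ are basis vectors and $d\le2kp$. Keeping the same sign, define
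$$\Psi_\xi=\pm\sum_{I\subseteq[d],\ |I|\text{ even}}\operatorname{sgn}(I)\,\operatorname{Pf}[K_0(e_i,e_j)]_{i,j\notin I}\prod_{i\in I}e_i,\qquad\Psi_\xi^R=\frac{\Psi_\xi+\Theta\Psi_\xi}2.\tag{4.3}$$
Here $\operatorname{sgn}(I)$ is the sign of the permutation listing $I$ before its complement.

Almost surely the vertices have distinct times. Each matrix in (4.3) then splits, after reordering, into blocks $[i\operatorname{sgn}(j-j')]$, so its Pfaffian has modulus zero or one. Also
$$e=\frac{e+\Theta e}2+i\,\frac{e-\Theta e}{2i}.$$
The two fractions are real vectors in the cell of $e$, each of norm at most $\|e\|$.

Let $\chi\in\{0,1,2\}^d$ record, for each $e_i$, whether it is contracted by $K_0$, replaced by the first fraction, or replaced by the second. Expanding (4.3) gives
$$\Psi^R_\xi=\sum_\chi c_\chi\,w_1\cdots w_{2q},\qquad c_\chi\in[-1,1],$$
where $q\le kp$ and the real vectors $w_j$ depend on $\chi$. If $\chi$ leaves an odd number of vectors, set $c_\chi=0$ and $q=0$.

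Let $\Sigma$ be the Gram matrix of the $w_j$, and put
$$(f_1,\dots,f_{2q})=\tfrac12(w_1,\dots,w_{2q})(I+\Sigma)^{-1/2}.$$
The Gram matrix of the $f_j$ is at most $I/4$, and $w_1\cdots w_{2q}=4^q\det(I+\Sigma)^{1/2}f_1\cdots f_{2q}$. Hadamard's inequality gives $\det(I+\Sigma)\le B^{2q}$. Hence, for uniform $\chi$,
$$\Psi^R_\xi=(36B)^{kp}\,\mathbb E_\chi[t_\chi f_1\cdots f_{2q}],\qquad t_\chi:=\frac{3^d4^qc_\chi\det(I+\Sigma)^{1/2}}{(36B)^{kp}}\in[-1,1].\tag{4.4}$$

A *decorated polymer* is a triple $\eta=(\xi,\chi,\sigma)$ with $\sigma\in\{\pm1\}^q$. It inherits $p$ and $S$ from $\xi$. Its *frame* is the list
$$(\sigma_1f_1,f_2,\ \sigma_2f_3,f_4,\ \dots,\ \sigma_qf_{2q-1},f_{2q}).$$
We give decorated polymers the nonnegative measure
$$\lambda(d\eta)=\Big(1+t_\chi\prod_{j=1}^q\sigma_j\Big)\lambda_0(d\xi)\operatorname{Unif}(d\chi)\operatorname{Unif}(d\sigma).\tag{4.5}$$
Its marginal on $\xi$ is at most $2\lambda_0$.

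### 4.3. The positive expansion

A *configuration* $\omega$ is a set of decorated polymers with pairwise disjoint supports. Let $A_\omega\subseteq\mathcal C$ be the set of uncovered cells. Let $G_\omega$ be the matrix of $K_1$ on the concatenated frames, and let $\Omega$ denote a direct sum of blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the matching size. Define
$$P(\omega)=\operatorname{Pf}(\Omega+G_\omega),$$
$$Q(A)=\sum_{l\ge0}\frac{(-1)^l}{l!}\int\mathbf 1\{S(\xi_1),\dots,S(\xi_l)\text{ are disjoint subsets of }A\}\prod_{j=1}^l\lambda_0(d\xi_j).$$

**Theorem 4.3 (Positive expansion).** Under Assumptions 2.2 and 2.3, $P(\omega)>0$ for every configuration, $Q(A)>0$ for every $A\subseteq\mathcal C$, and
$$\frac Z{Z_0}=\int_{\text{configurations}}P(\omega)\,Q(A_\omega)\,\lambda^\otimes(d\omega).\tag{4.6}$$

Real vectors join the times $\tau$ and $\beta-\tau$, so (4.6) does not decompose the Gibbs state into physical Gaussian states. This is why it can hold where no such decomposition exists.

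## 5. Monte Carlo estimation and extensions

### 5.1. The birth-and-death chain

For $z\in[0,1]$, let
$$\pi_z(d\omega)=\Xi(z)^{-1}z^{|\omega|}P(\omega)Q(A_\omega)\lambda^\otimes(d\omega)$$
be the normalized measure on configurations. Then $\Xi(1)=Z/Z_0$ and $\Xi(0)=Q(\mathcal C)$. Write $\omega+\eta=\omega\cup\{\eta\}$, and define
$$\rho(A,S)=\mathbf 1\{S\subseteq A\}\frac{Q(A\setminus S)}{Q(A)},\qquad r(\omega,\eta)=\frac{P(\omega+\eta)}{P(\omega)}.$$
The birth ratio is $R(\omega,\eta)=r(\omega,\eta)\rho(A_\omega,S(\eta))$, with $R=0$ if $S(\eta)\not\subseteq A_\omega$.

Lemmas B.1 and B.2 show that $\rho\le2^{|S|}$ and $r\le(4/3)^{kp}$. Although $Q$ is not computed, Lemma B.1 provides an exact coin with success probability $2^{-|S|}\rho(A,S)$.

**Algorithm 1 (one step at activity $z$).** Choose a uniform cell $y$. Perform one of the following, each with probability $1/2$.

- *Death.* If some $\eta\in\omega$ has $\min S(\eta)=y$, remove it.
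- *Birth.*
  1. Draw $\xi$ from $\mathbf 1\{y\in S\}\,2(4/3)^{kp}2^{|S|}\lambda_0$. Stop unless the draw succeeds, $\min S=y$, and $S\subseteq A_\omega$.
  2. Choose $\chi$ and $\sigma$ uniformly, and put $\eta=(\xi,\chi,\sigma)$. Continue with probability $\frac z2(1+t_\chi\prod_j\sigma_j)(3/4)^{kp}r(\omega,\eta)$.
  3. Add $\eta$ with probability $2^{-|S|}\rho(A_\omega,S)$.

Multiplying these factors shows that a birth at $y$ adds a polymer drawn from
$$\mathbf 1\{\min S(\eta)=y\}\,zR(\omega,\eta)\,\lambda(d\eta).\tag{5.1}$$

### 5.2. Main results

**Theorem 5.1 (Rapid mixing).** Under Assumptions 2.2 and 2.3, Algorithm 1 is reversible for $\pi_z$. Started from the empty configuration, its law after $t$ steps is within $Ne^{-t/(4N)}$ of $\pi_z$ in total variation.

**Theorem 5.2 (Approximation of the partition function).** Under Assumptions 2.2 and 2.3, for every $\varepsilon\in(0,1]$, a randomized classical algorithm returns $\widehat Z$ with
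$$\mathbb P\big(|\log\widehat Z-\log Z|\le\varepsilon\big)\ge3/4.$$
It uses $O(N^3\varepsilon^{-2}\log^2(2N/\varepsilon))$ steps of Algorithm 1. Its running time is polynomial in $n$, the number of terms of $V$, $1+\beta\Delta$, $L$ and $1/\varepsilon$.

Taking medians of independent runs increases the success probability in the usual way.

**Remark 5.3 (Precision).** We count operations on real numbers, including elementary functions, Hermitian diagonalization and uniform sampling. For rational input, polynomially many bits suffice. Rounding times to $b$ bits preserves their order and their intervals, except with probability $2^{-b}$ times a polynomial. Given this discrete data, every branching probability has Lipschitz constant at most exponential in a polynomial and can be evaluated to $b$ bits in polynomial time. Here we use that $I+\Sigma$ and $\Omega+G_\omega$ have singular values at least $3/4$. For polynomially large $b$, the exact and rounded runs therefore make the same decisions with high probability.

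### 5.3. Proof outline and technical challenges

Three difficulties have to be overcome.

**Positivity.** Reflection in time makes each Pfaffian real. Whitening gives $\|G_\omega\|\le1/4$ for every configuration, because disjoint polymers have orthogonal frames. The Pfaffian of $\Omega+G_\omega$ therefore cannot change sign, however many polymers are present.

**Constant terms.** Replacing a monomial by a mixture of products of quadratic factors introduces an unwanted constant. We subtract it by adding polymers of negative activity. Their total contribution is $Q(A_\omega)$, which is positive by diluteness.

**Long-range dependence.** The weight $P$ couples all polymers. However, the influence of one polymer on another is quadratic in the matrix elements between their frames. Bessel's inequality makes these influences summable using only an operator-norm bound.

### 5.4. Extension to correlations and ground states

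In the following two results $k$ is fixed.

**Corollary 5.4 (Thermal expectations).** Suppose Assumption 2.2 holds and $U\le U_*/2$. For any nonempty even set $X$ with $|X|\le2k$, the expectation $\operatorname{tr}(\Gamma_Xe^{-\beta H})/Z$ can be estimated within $\varepsilon\in(0,1]$, with probability at least $3/4$, in time polynomial in $n$, $1+\beta\Delta$, $L$ and $1/\varepsilon$.

**Corollary 5.5 (Ground-state energy).** Suppose Assumption 2.2 holds with $\Delta>0$. Put $L_\Delta=\log_2(2+W/\Delta)$, and suppose $U\le\Delta/(C_0L_\Delta)^k$. The smallest eigenvalue of $H$ can be estimated within $\varepsilon$, with probability at least $3/4$, in time polynomial in $n$, $L_\Delta$ and $1+\Delta/\varepsilon$.

---

# Supplementary material

## A. Proofs for Section 3

### A.1. Proof of Lemma 3.1

Write $O(\tau)=e^{\tau H_0}Oe^{-\tau H_0}$, and let $\langle\cdot\rangle_0$ be the free Gibbs expectation. Dyson's formula gives
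$$\frac Z{Z_0}=\sum_{p\ge0}(-1)^p\int_{\beta>\tau_1>\dots>\tau_p>0}\langle V(\tau_1)\cdots V(\tau_p)\rangle_0\,d\tau.$$
The anticommutation relations give $\gamma(\tau)=e^{-\tau h}\gamma$ and $\langle\gamma\gamma^\top\rangle_0=I+\tanh(\beta h/2)$. Thus $\langle\gamma_a(\tau)\gamma_b(\tau')\rangle_0=g(\tau-\tau')_{ab}$ whenever $\tau>\tau'$, or $\tau=\tau'$ and $a\ne b$. Since $h^\top=\bar h=-h$,
$$g(s)^\top=\overline{g(s)}=-g(-s).\tag{A.1}$$
In particular, $K$ is antisymmetric.

By Wick's theorem, $\langle\prod_j\Gamma_{X_j}(\tau_j)\rangle_0$ is the corresponding Pfaffian of $K$; the factor $i$ in (3.2) accounts for the phases of the $\Gamma_X$. This Pfaffian is symmetric in the vertices, since each has even degree. We may therefore remove the time ordering and divide by $p!$. Hölder's inequality for Schatten norms bounds each expectation by one. As $\nu$ is finite, the series converges absolutely. ∎

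### A.2. Proof of Theorem 3.2

Sly and Sun (2014) prove the following. If $d\ge3$ and $\tanh b>1/(d-1)$, then
$$\sum_{s\in\{\pm1\}^{\mathcal V}}\exp\Big(-b\sum_{xy\text{ an edge}}s_xs_y\Big)$$
has no FPRAS on $d$-regular graphs with vertex set $\mathcal V$, unless $\mathrm{NP}=\mathrm{RP}$. Take $d=3$ and $b=1$.

Represent the spins by the commuting operators $s_x=i\gamma_{2x-1}\gamma_{2x}$, and put
$$H_0=\frac\Delta2\sum_xs_x,\qquad V=-H_0+\frac1\beta\sum_{xy\text{ an edge}}s_xs_y.$$
Every $E_j$ equals $\Delta$, and $U=\Delta/2+3/\beta\le4\Lambda$. The trace $Z$ equals the Ising sum. ∎

## B. Proofs for Section 4

### B.1. Proof of Lemma 4.1

The reflection identity holds for $K$ by (A.1) and for $K_0$ by inspection, so it holds for $K_1$. It remains to prove the norm bound.

**Step 1: reduction to one energy.** Rescale so that $\ell=1$. Then $\beta=m$, and every eigenvalue $E$ of $h$ satisfies $|E|\le2^J$. By (3.1), $|E|\ge1/2$ if $m\ge2$.

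Let $w_b(\kappa)=2b/(b^2+\kappa^2)$ be the Fourier transform of $e^{-b|s|}$, and put $w=\sum_{j=0}^Jw_{2^j}$. For a finitely supported function $\mu$ on one interval, define
$$|\mu|^2=\int w(\kappa)\Big|\sum_\tau\mu(\tau)e^{-i\kappa\tau}\Big|^2\frac{d\kappa}{2\pi}.$$
On several intervals, add the squared norms. If $u=\sum u_a(\tau)e_{a,\tau}$, then $\|u\|^2=40\sum_a|u_a|^2$. The *norm* of a kernel $\varphi$ will mean the least $c$ for which
$$\Big|\sum_{\tau,\tau'}\mu(\tau)\varphi(\tau,\tau')\mu'(\tau')\Big|\le c\,|\mu|\,|\mu'|.$$

A unitary change of the index $a$ preserves $\sum_a|u_a|^2$. By diagonalizing $h$ and applying Cauchy–Schwarz, it suffices to bound by $40$ the norm of
$$\varphi_E(\tau,\tau')=(\operatorname{sgn}s+t)e^{-sE}-\mathbf 1\{\tau\sim\tau'\}\operatorname{sgn}s,$$
where $s=\tau-\tau'$ and $t=\tanh(mE/2)$. Since $\varphi_{-E}(\tau,\tau')=-\varphi_E(\tau',\tau)$, we may assume $E\ge0$.

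We use two consequences of Fourier inversion and Cauchy–Schwarz.

(a) If $F$ is continuous and integrable and $|\widehat F|\le cw$, then $F(\tau-\tau')$ has norm at most $c$ on one interval.

(b) If $1/2\le E\le2^J$, then $|\sum_\tau\mu(\tau)e^{-E|\tau-\tau_0|}|\le\sqrt2\,|\mu|$ for every $\tau_0$ and every $\mu$ on one interval.

For (b), note that $\int w_E\,d\kappa/2\pi=1$. Also $w_E\le2w_b$ whenever $b/2\le E\le2b$, so $w_E\le2w$.

**Step 2: diagonal blocks with $E\le1$.** For any $t,E\in[0,1]$, the function
$$F(s)=(\operatorname{sgn}s+t)e^{-sE}-\operatorname{sgn}s$$
is continuous on $[-1,1]$. On each side of zero, $|F|$, $|F'|$ and $|F''|$ are at most $3$. Extend $F$ linearly to zero at $\pm2$, and by zero beyond. Then $\|F\|_1\le9$, and $F'$ has total variation at most $30$. Hence
$$|\widehat F(\kappa)|\le\frac{39}{1+\kappa^2}\le20\,w(\kappa).$$
By (a), the block has norm at most $20$.

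**Step 3: diagonal blocks with $E>1$.** Translate the interval to $(0,1)$, and write
$$\varphi_E=\big[(\operatorname{sgn}s+1)e^{-s}-\operatorname{sgn}s\big]+(\operatorname{sgn}s+1)(e^{-sE}-e^{-s})-(1-t)e^{-sE}.$$
The first term has norm at most $20$ by Step 2. The second is continuous and has Fourier transform $-2\int_1^E(b+i\kappa)^{-2}\,db$. The modulus of this transform is at most
$$\sum_{j<J}\int_{2^j}^{2^{j+1}}\frac{2\,db}{b^2+\kappa^2}\le w(\kappa),$$
so the second term has norm at most $1$.

Up to sign, the third term is $(1-t)e^E\cdot e^{-E\tau}\cdot e^{-E(1-\tau')}$. Since $(1-t)e^E\le2e^{-(m-1)E}\le2$, fact (b) bounds its norm by $4$. Every diagonal block therefore has norm at most $25$.

**Step 4: off-diagonal blocks.** These occur only when $m\ge2$, so $E\ge1/2$. Let $\tau\in I_j$ and $\tau'\in I_{j'}$, and let $d\in\{1,\dots,m-1\}$ be congruent to $j-j'$ modulo $m$. Using $1-t=(1+t)e^{-mE}$ when $j<j'$, we obtain
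$$\varphi_E(\tau,\tau')=\pm(1+t)e^{-E(d-1)}\,e^{-E(\tau-j+1)}\,e^{-E(j'-\tau')}.$$
By (b), this block has norm at most $4e^{-(d-1)/2}$. Each $d$ occurs once in every block row and column. The Schur test bounds the norm of the whole kernel by
$$25+\frac4{1-e^{-1/2}}<40.\qquad∎$$

### B.2. Proof of Lemma 4.2

Put $\delta=2U/\Lambda$. By (3.1), the vertices touching one cell have $\nu$-mass at most $\delta$. Those overlapping a given vertex have mass at most $2k\delta$.

Choose $p$ with probability $2^{-p}$, and choose a uniform labelled tree on $[p]$, rooted at $1$. Draw $\alpha_1$ from $\nu/\delta$ restricted to the vertices touching $y$. Draw each child from $\nu/(2k\delta)$ restricted to the vertices overlapping its parent. If all draws succeed, return $\xi=\{\alpha_1,\dots,\alpha_p\}$.

Let $n_y(\xi)$ count the vertices of $\xi$ that touch $y$, and let $T(\xi)$ count the spanning trees of its overlap graph. By Cayley's formula, the output has density
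$$\frac{2^{-p}(p-1)!\,n_y(\xi)\,T(\xi)}{p^{p-2}\,\delta\,(2k\delta)^{p-1}}\ge(4ek\delta)^{-p}\tag{B.1}$$
with respect to $\nu^\otimes$ on polymers touching $y$. Outputs of size $p$ have probability at most $2^{-p}$. The polymers of size $p$ touching $y$ therefore have $\nu^\otimes$-mass at most $(2ek\delta)^p$.

Since $B\le121L$, $60ek^2\le200^k$ and $200\cdot396\cdot121<C_0$, Assumption 2.3 gives
$$2ek\delta\,(396B)^k\le\frac1{15k}.$$
Summing the geometric series proves (4.2). The same inequality shows that $F(\xi)(36B)^{kp}$ is at most the density (B.1). That density is computable by Kirchhoff's theorem, so one rejection step gives the required draw. ∎

### B.3. The hard-core factor

Write $\rho(A,y)=\rho(A,\{y\})$ and $A-y=A\setminus\{y\}$. For $S=\{y_1<\dots<y_l\}$, telescoping gives
$$\rho(A,S)=\prod_{j=1}^l\rho(A\setminus\{y_1,\dots,y_{j-1}\},y_j).\tag{B.2}$$
Since $|S|2^{|S|}\le8^{kp}$, (4.2) implies
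$$\int_{y\in S}|S|\,2^{|S|}\,d\lambda_0\le\theta.\tag{B.3}$$

**Lemma B.1.** Under Assumption 2.3, the following hold.

(i) $Q(A)>0$ for all $A$, and $1\le\rho(A,y)\le2$ for $y\in A$.

(ii) There are numbers $D(y,x)\ge0$ with $\sum_yD(y,x)\le3$ such that, for all $A,S,S'$,
$$|\rho(A,S)-\rho(A\setminus S',S)|\le2^{|S|}\sum_{y\in S}\sum_{x\in S'}D(y,x).$$

(iii) A coin with success probability $2^{-|S|}\rho(A,S)$ can be tossed exactly, using at most $2|S|$ recursive calls in expectation. Each call makes at most one draw from Lemma 4.2.

*Proof.* (i) At most one polymer in a disjoint family covers $y$, so
$$Q(A)=Q(A-y)-\int_{y\in S\subseteq A}Q(A\setminus S)\,d\lambda_0.$$
Induct on $|A|$, starting from $Q(\emptyset)=1$. The induction hypothesis gives $0<Q(A\setminus S)\le2^{|S|-1}Q(A-y)$. By (B.3),
$$(1-\theta)Q(A-y)\le Q(A)\le Q(A-y).$$
This proves (i). Dividing the recursion by $Q(A)$ also gives
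$$\rho(A,y)=1+\int_{y\in S}\rho(A,S)\,d\lambda_0\qquad(y\in A).\tag{B.4}$$

(ii) Put $D(y,x)=\max_A|\rho(A,y)-\rho(A-x,y)|$. The factors in (B.2) lie in $[0,2]$. Removing the cells of $S'$ one at a time and comparing the products factor by factor gives the stated inequality.

We have $D(x,x)\le2$. For $y\ne x$, (B.4) gives
$$D(y,x)\le\int_{y\in S}2^{|S|}\sum_{y'\in S}D(y',x)\,d\lambda_0.$$
Sum over $y$ and use (B.3). The result is $\sum_yD(y,x)\le2+\theta\sum_yD(y,x)$, so the sum is less than $3$.

(iii) By (B.2), it suffices to toss a coin with success probability $\rho(A,y)/2$. If $y\notin A$, return failure. Otherwise, return success with probability $1/2$. In the remaining case, draw a polymer from $\mathbf 1\{y\in S\}2^{|S|}\lambda_0$, returning failure if the draw fails. Then toss the $|S|$ coins corresponding to (B.2) recursively, and succeed if all of them succeed.

By (B.3), a call has at most $\theta$ children in expectation. The recursion thus terminates almost surely, with at most $1/(1-\theta)\le2$ calls in expectation. If the calls at depth $d$ are replaced by ideal coins, (B.4) shows that the output has exactly the required law. Depth $d$ is reached with probability at most $\theta^d$. Letting $d\to\infty$ proves exactness. ∎

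### B.4. The Pfaffian factor

**Lemma B.2.** Under Assumption 2.2, the following hold.

(i) $P(\omega)>0$, and $r(\omega,\eta)\le(4/3)^{kp(\eta)}$ whenever $\omega+\eta$ is a configuration.

(ii) If $\omega+\zeta$ is a configuration, there are numbers $\phi_y\ge0$ with $\sum_y\phi_y\le kp(\zeta)/3$ such that
$$|r(\omega+\zeta,\eta)-r(\omega,\eta)|\le(4/3)^{kp(\eta)}\sum_{y\in S(\eta)}\phi_y$$
for every $\eta$ with $S(\eta)\subseteq A_{\omega+\zeta}$.

*Proof.* (i) Frames with disjoint supports are orthogonal. The concatenated frame $(f_j)$ of $\omega$ therefore has Gram matrix at most $I/4$. By Lemma 4.1, $G_\omega$ is real and $\|G_\omega\|\le1/4$. Since $\Omega$ is orthogonal, $\Omega+tG_\omega$ is invertible for $t\in[0,1]$. Its Pfaffian is real and equals one at $t=0$, so $P(\omega)>0$.

On real vectors define the antisymmetric form
$$K_\omega(u,w)=K_1(u,w)-\sum_{i,j}K_1(u,f_i)\,[(\Omega+G_\omega)^{-1}]_{ij}\,K_1(f_j,w).$$
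Since $\sum_j|K_1(f_j,w)|^2\le\|w\|^2/4$, this form has norm at most $1+\frac14\cdot\frac43=\frac43$. Let $M_{\eta\zeta}$ be its matrix between the frames of $\eta$ and $\zeta$. Then $\|M_{\eta\zeta}\|\le1/3$. The Schur complement formula gives
$$r(\omega,\eta)^2=\det(\Omega+M_{\eta\eta})\le(4/3)^{2kp(\eta)}.$$

(ii) A second Schur complement gives
$$\frac{r(\omega+\zeta,\eta)^2}{r(\omega,\eta)^2}=\det(I-Y),\qquad Y=(\Omega+M_{\eta\eta})^{-1}M_{\eta\zeta}(\Omega+M_{\zeta\zeta})^{-1}M_{\zeta\eta}.$$
Both inverses have norm at most $3/2$, and $M_{\zeta\eta}=-M_{\eta\zeta}^\top$. Hence $\|Y\|\le1/4$, and the trace norm satisfies $\|Y\|_1\le\frac94\|M_{\eta\zeta}\|_F^2$. The logarithmic series gives $|\log\det(I-Y)|\le\frac43\|Y\|_1$. Therefore
$$\Big|\log\frac{r(\omega+\zeta,\eta)}{r(\omega,\eta)}\Big|\le\frac32\|M_{\eta\zeta}\|_F^2.\tag{B.5}$$

Complete the real vectors to a Hilbert space, and let $\Pi_y$ be the orthogonal projection onto cell $y$. For each vector $f_j^\zeta$ in the frame of $\zeta$, write $K_\omega(\cdot,f_j^\zeta)=(\cdot,g_j)$. Then $\|g_j\|\le\frac43\cdot\frac12=\frac23$. The frame of $\eta$ is supported on $S(\eta)$ and has Gram matrix at most $I/4$, so
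$$\|M_{\eta\zeta}\|_F^2\le\frac14\sum_{y\in S(\eta)}\sum_j\|\Pi_yg_j\|^2.$$
Set $\phi_y=\frac38\sum_j\|\Pi_yg_j\|^2$, which does not depend on $\eta$. Then
$$\sum_y\phi_y\le\frac38\cdot2kp(\zeta)\cdot\frac49=\frac{kp(\zeta)}3.$$
Combine (B.5), part (i) and the inequality $|a-b|\le\max(a,b)\,|\log(a/b)|$ to finish. ∎

### B.5. Proof of Theorem 4.3

Positivity follows from Lemmas B.1 and B.2. For the identity, we use the addition formula for antisymmetric matrices,
$$\operatorname{Pf}(M+M')=\sum_{|I|\text{ even}}\operatorname{sgn}(I)\operatorname{Pf}(M_{I^c})\operatorname{Pf}(M'_I).\tag{B.6}$$

**Step 1: polymers.** Split the vertex set in (3.3) into its connected components, and apply (B.6) to $K=K_0+K_1$. The matrix of $K_0$ is block diagonal over the components. A term vanishes unless $I$ meets every component evenly, and in that case the $K_0$-Pfaffian and the sign both factor. Hence
$$\frac Z{Z_0}=\sum_{l=0}^N\frac1{l!}\int\mathbf 1\{\text{disjoint supports}\}\,\langle\Psi_{\xi_1}\cdots\Psi_{\xi_l}\rangle_{K_1}\prod_j\nu^\otimes(d\xi_j),\tag{B.7}$$
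where each $\xi_j$ ranges over polymers.

**Step 2: reflection.** Let $\bar\xi$ be obtained from $\xi$ by replacing each time $\tau$ with $\beta-\tau$. This map preserves $\nu^\otimes$ and $S(\xi)$. By Lemma 4.1, $\Psi_{\bar\xi}=\Theta\Psi_\xi$. Changing variables in each polymer separately, we may replace every $\Psi_{\xi_j}$ in (B.7) by $\Psi^R_{\xi_j}$.

**Step 3: quadratic factors.** Put $\Phi_\eta=\prod_{j=1}^q(1+\sigma_jf_{2j-1}f_{2j})$. Averaging over the signs gives
$$\mathbb E_\sigma\Big[\Big(1+t_\chi\prod_j\sigma_j\Big)\Phi_\eta\Big]=1+t_\chi f_1\cdots f_{2q},$$
also when $q=0$. By (4.4) and (4.5),
$$\Psi_\xi^R\,\nu^\otimes(d\xi)=\int_{\chi,\sigma}\Phi_\eta\,\lambda(d\eta)-\lambda_0(d\xi).$$

Substitute this identity into (B.7) and expand. The polymers assigned the first term form a configuration $\omega$. Those assigned the second have disjoint supports in $A_\omega$ and sum to $Q(A_\omega)$. Finally, (B.6) gives
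$$\Big\langle\prod_{\eta\in\omega}\Phi_\eta\Big\rangle_{K_1}=\operatorname{Pf}(\Omega+G_\omega)=P(\omega).$$
These integrals converge absolutely by (4.2), since there are at most $N$ polymers and $P(\omega)\le\prod_{\eta\in\omega}(4/3)^{kp(\eta)}$. ∎

## C. Proofs for Section 5

### C.1. Proof of Theorem 5.1

**Step 1: reversibility.** The definitions of $\lambda^\otimes$ and $R$ give, for nonnegative $F$,
$$\mathbb E_{\pi_z}\sum_{\eta\in\omega}F(\omega\setminus\{\eta\},\eta)=\mathbb E_{\pi_z}\int F(\omega,\eta)\,zR(\omega,\eta)\,\lambda(d\eta).\tag{C.1}$$
In one step, each present polymer dies with probability $1/(2N)$. By (5.1), the birth kernel is $zR\lambda/(2N)$. Thus (C.1) is detailed balance.

We have $R\le(16/3)^{kp}$ and $2p(16/3)^{kp}\le11^{kp}$. Since the marginal of $\lambda$ is at most $2\lambda_0$, (4.2) implies
$$\int_{y\in S(\eta)}p\,(16/3)^{kp}\,\lambda(d\eta)\le\theta.\tag{C.2}$$

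**Step 2: the influence of one polymer.** Let $\omega+\zeta$ be a configuration. Lemmas B.1 and B.2 give
$$|R(\omega+\zeta,\eta)-R(\omega,\eta)|\le(16/3)^{kp(\eta)}\sum_{y\in S(\eta)}\Big\{\phi_y+\sum_{x\in S(\zeta)}D(y,x)\Big\}.$$
If $S(\eta)\subseteq A_{\omega+\zeta}$, this follows by changing the two factors of $R$ in turn. If $S(\eta)\subseteq A_\omega$ meets $S(\zeta)$, then $\rho(A_{\omega+\zeta},S(\eta))=0$, and Lemmas B.1(ii) and B.2(i) suffice. In all other cases both terms vanish.

Multiply by $p(\eta)$, integrate, and use (C.2):
$$\int p(\eta)\,|R(\omega+\zeta,\eta)-R(\omega,\eta)|\,\lambda(d\eta)\le\theta\Big\{\frac{kp(\zeta)}3+3|S(\zeta)|\Big\}\le7k\theta\,p(\zeta)=\frac{p(\zeta)}2.$$
Define $d(\omega,\omega')=\sum_{\eta\in\omega\triangle\omega'}p(\eta)$. Pass from $\omega$ to $\omega'$ through $\omega\cap\omega'$, one polymer at a time. Every intermediate set is a configuration, so
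$$\int p(\eta)\,|R(\omega,\eta)-R(\omega',\eta)|\,\lambda(d\eta)\le\tfrac12\,d(\omega,\omega').\tag{C.3}$$

**Step 3: coupling.** Run two chains with the same cell and the same type of move. For births, use a common draw from $\mathbf 1\{\min S=y\}(16/3)^{kp}\lambda$ and a common uniform variable for acceptance.

Deaths decrease the expected distance by $d/(2N)$. By (C.3), births increase it by at most $d/(4N)$. The expected distance therefore contracts by the factor $1-1/(4N)$.

Start one chain from $\emptyset$ and the other from $\pi_z$. By (C.1) and (C.2), their initial expected distance is at most $N\theta\le N$. Distinct configurations have distance at least one, and the coupling inequality completes the proof. ∎

### C.2. Proof of Theorem 5.2

List the cells as $y_1,\dots,y_N$, and put $A_j=\{y_j,\dots,y_N\}$. By (B.2), $1/Q(\mathcal C)=\prod_j\rho(A_j,y_j)$. Differentiating the polynomial $\Xi$ gives $\Xi'(z)/\Xi(z)=\mathbb E_{\pi_z}\int R\,d\lambda$. Therefore
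$$\log\frac Z{Z_0}=-\sum_{j=1}^N\log\rho(A_j,y_j)+Nb,\qquad b:=\frac1N\int_0^1\mathbb E_{\pi_z}\int R(\omega,\eta)\,\lambda(d\eta)\,dz.\tag{C.4}$$
By (5.1), $b$ is the success probability of the following trial. Choose $z$ uniformly, sample $\omega$ from $\pi_z$, and attempt a birth of activity one at a uniform cell.

**Accuracy.** Set
$$M=\lceil8N^2\varepsilon^{-2}\log(16(N+1))\rceil,\qquad t=\lceil4N\log(4N^2/\varepsilon)\rceil.$$
Estimate each $\rho(A_j,y_j)/2$ by the mean of $M$ coins, clipped to $[1/2,1]$. Estimate $b$ from $M$ independent trials, using $t$ steps of Algorithm 1 in place of an exact sample. By Theorem 5.1, this changes the success probability by at most $\varepsilon/(4N)$.

By Hoeffding's inequality, all $N+1$ means are within $\varepsilon/(4N)$ of their expectations, except with probability
$$2(N+1)e^{-M\varepsilon^2/(8N^2)}\le1/8.$$
The logarithm is $2$-Lipschitz on $[1/2,1]$. On this event, each of the two terms in (C.4) has error at most $\varepsilon/2$. Adding the explicit value $\log Z_0$ gives $\log\widehat Z$.

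**Running time.** There are $O(Mt)$ steps and initial coin tosses. The support of a birth proposal has bounded expected size, by (4.2). By Lemma B.1(iii), the expected total number of calls and draws is $O(Mt)$.

By Markov's inequality, this number is at most some $T=O(Mt)$ with probability at least $15/16$. With probability at least $15/16$, each of the first $T$ draws chooses $p\le\lceil\log_2(16T)\rceil$. We stop and return an arbitrary value if either bound is exceeded.

Otherwise, every configuration has at most $N$ polymers, each with $O(k\log T)$ frame vectors. All required determinants, Pfaffians and Gram matrices have polynomial size. Their entries are computed from (3.2) and (4.1), with $O(L)$ terms for each inner product of basis vectors. The running time is thus polynomial as stated, and the total failure probability is at most $1/4$. ∎

### C.3. Proofs of Corollaries 5.4 and 5.5

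For Corollary 5.4, let $F(s)=\log\operatorname{tr}e^{-\beta(H+s\Gamma_X)}$. The required expectation is $-F'(0)/\beta$. Duhamel's formula and Hölder's inequality give $0\le F''\le\beta^2$.

Take $s=\varepsilon(C_0L)^{-k}/(2\beta)$. Then $s\le U_*/2$, so Theorem 5.2 applies to both $H$ and $H+s\Gamma_X$. Estimate $F(0)$ and $F(s)$ within $\varepsilon\beta s/4$, each with probability at least $7/8$. The estimate $\{\widehat F(0)-\widehat F(s)\}/(\beta s)$ has error at most $\beta s/2+\varepsilon/2\le\varepsilon$.

For Corollary 5.5, take $\beta=\max(1/\Delta,n/\varepsilon)$. Then $\Lambda=\Delta$, so Assumption 2.3 holds. The smallest eigenvalue $E_{\min}$ of $H$ satisfies
$$E_{\min}-\frac{n\log2}{2\beta}\le-\frac{\log Z}\beta\le E_{\min}.$$
Estimate $\log Z$ within one by Theorem 5.2. Then $-\beta^{-1}\log\widehat Z$ differs from $E_{\min}$ by at most $(1+\frac n2\log2)/\beta\le n/\beta\le\varepsilon$. Since $\beta\Delta\le1+n\Delta/\varepsilon$, the running time is polynomial in the stated parameters. ∎
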